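# A Superlinear Lower Bound on Additions for the Elementary Symmetric Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove superlinear lower bounds on the number of additions and subtractions in a straight-line program, when multiplications, divisions and constants are free:

1. Over any field, the elementary symmetric functions of $n$ variables require $(1-o(1))\,n\log n/\log\log n$ additions. So do multipoint evaluation and interpolation. Up to the factor $\log\log n$, this is the additive counterpart of Strassen's 1973 bound on multiplications.
2. A bound of the same order holds for three single polynomials: the middle elementary symmetric polynomial and, in characteristic zero, the resultant and the Vandermonde determinant.
3. In characteristic zero, an explicit polynomial with $0/1$ coefficients, in $n$ variables and of degree at most $n$, has additive complexity of exact order $n\log n/\log\log n$.

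The proofs rest on one fact: each minor of the logarithmic Jacobian of a computation is multi-affine in one parameter per addition.

## 1. Introduction and Main Results

Strassen's degree bound [Str73] shows that several basic problems on $n$ variables need about $n\log n$ multiplications and divisions, even if additions are free. We study the opposite situation, in which only additions and subtractions are charged.

Let $K$ be a field. A **straight-line program** starts from the variables and the elements of $K$. It repeatedly applies $+,-,\times,\div$ to earlier results, and never divides by the zero function. The **additive complexity** $\sigma(f_1,\ldots,f_m)$ is the least number of steps $\pm$ in a program whose results include $f_1,\ldots,f_m$. There is no restriction on the depth, the constants, or the degrees of intermediate results.

Throughout, logarithms are to base $2$ and
$$\Lambda(n):=\frac{n\log n}{\log\log n}.$$

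### 1.1 Symmetric Functions, Evaluation and Interpolation

The classical lower bounds on additions count parameters. They show, for instance, that Horner's rule uses the fewest additions for a generic polynomial [Pan66], but such bounds are at most linear in the number of inputs.

Borodin and Cook [BC76] looked for an invariant that controls additions, and found one in the number of real roots. Grigoriev [Gri82] and Risler [Ris85] sharpened their estimate using Khovanski's theory of fewnomials [Kho91], and Rojas [Roj02] studied $p$-adic roots. (See [BCS97, Ch. 12] for a survey.) None of this work decides the additive version of Strassen's original example. Let $e_c$ denote the elementary symmetric polynomial of degree $c$.

**Problem 1.** Can $e_1,\ldots,e_n$ be computed from $x_1,\ldots,x_n$ with $O(n)$ additions and subtractions? ∎

The answer is no.

**Main Theorem 1.** *Over any field, each of the following tasks has additive complexity at least $(1-o(1))\Lambda(n)$.*

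1. *Given $x_1,\ldots,x_n$, compute $e_1(x),\ldots,e_n(x)$.*
2. *Given $x_1,\ldots,x_n$ and the coefficients of $P=\sum_{c=0}^{n-1}\alpha_cX^c$, compute $P(x_1),\ldots,P(x_n)$.*
3. *Given $x_1,\ldots,x_n$ and $P(x_1),\ldots,P(x_n)$, compute the coefficients of $P$.*

To our knowledge, only linear lower bounds were known for these tasks. All three can be done with $n(\log n)^{O(1)}$ operations in total [BCS97, Chs. 2–3].

### 1.2 Single Polynomials

Baur and Strassen [BS83] extended the degree bound to single polynomials by showing that a gradient costs little more than the function. Their construction turns multiplications into additions, so it does not preserve additive complexity. We use second logarithmic derivatives instead.

**Main Theorem 2.** *Over any field,*
$$\sigma\big(e_{\lfloor n/2\rfloor}(x_1,\ldots,x_n)\big)\ge\left(\tfrac14-o(1)\right)\Lambda(n).$$
*Over any field of characteristic zero, each of*
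$$\prod_{i,l=1}^n(y_l-x_i)\qquad\text{and}\qquad\prod_{1\le i<j\le n}(x_j-x_i)$$
*has additive complexity at least $\left(\tfrac12-o(1)\right)\Lambda(n)$.*

### 1.3 Polynomials Whose Additive Complexity Can Be Determined

Our last result gives matching upper and lower bounds. For integers $\ell\ge2$ and $\gamma\ge1$, put $B:=\ell^3$ and
$$F_{\gamma,\ell}:=1+\sum_{h=1}^{\gamma}\sum_{i=1}^{\ell}\sum_{j=0}^{\ell-1}y_{h,j}\,x_{h,i}^{B^j}.$$
This polynomial has $n=2\gamma\ell$ variables, degree at most $\ell^{3\ell}$, and $N=\gamma\ell^2=n\ell/2$ nonconstant terms.

**Main Theorem 3.** *In characteristic zero, $N/4\le\sigma(F_{\gamma,\ell})\le N$.*

So summing the terms one at a time is optimal up to a factor of $4$. Taking $\ell$ maximal subject to $\ell^{3\ell}\le n$ (and leaving a few variables unused) gives a polynomial of degree at most $n$ with additive complexity $\Theta(\Lambda(n))$.

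**Remark 1.** We do not know whether the factor $\log\log n$ can be removed from Main Theorems 1 and 2. Remark 3 below explains where it enters. ∎

We first compare these results with earlier ones, and then prove them in the order stated.

## 2. Comparison with Earlier Lower Bounds

### 2.1 Degrees and Roots

The degree of a map says nothing about its additive complexity.

**Example 1 (Powers).** The map $(x_1,\ldots,x_n)\mapsto(x_1^n,\ldots,x_n^n)$ has degree $n^n$, which exceeds the degree $n!$ of $(e_1,\ldots,e_n)$. Yet it needs no additions. Likewise $x_1^n+\cdots+x_n^n$, the standard example for [BS83], needs only $n-1$ additions. ∎

Counting real solutions avoids this difficulty, but loses too much.

**Example 2 (Fewnomials).** For suitable real $c_i$, the system $e_1=c_1,\ldots,e_n=c_n$ has $n!$ nondegenerate real solutions. A program with $s$ additions turns it into a system with $O(n+s)$ monomials. Khovanski's theorem then gives $n!\le2^{O((n+s)^2)}$, which holds even for $s=0$. A root bound as strong as $(n+s)^{O(n+s)}$ would still be consistent with $s=O(n)$. ∎

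### 2.2 Restricted and General Circuits

Superlinear bounds on additions are classical for linear circuits with bounded coefficients [Mor73]. Shoup and Smolensky [SS97] proved superlinear size bounds for evaluation and interpolation at suitable fixed nodes, for circuits of restricted depth.

Their method is the closest antecedent of ours. They bound the dimension of the space spanned by products of entries of a matrix, and we take this kind of dimension count from them. We apply it to products of **minors**, which removes the dependence on depth. We take these minors from matrices of **logarithmic** derivatives, which makes multiplications free. The way a determinant behaves under a rank-one change, used in Lemma 2, is of course classical.

Superpolynomial lower bounds for general arithmetic circuits were announced in November 2026 (see the introduction of [NC26]). Those results concern polynomials with no small circuits at all. The functions treated here have circuits of nearly linear size, and the question is how many of the gates must be additions.

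## 3. Proving Main Theorem 1

We show that a program with few additions forces certain products of minors into a small vector space. We then exhibit many independent products of minors.

### 3.1 Minors of the Logarithmic Jacobian

In this subsection $x=(x_1,\ldots,x_\nu)$ denotes the list of all input variables. Put $D_i:=x_i\,\partial/\partial x_i$. For $g\in K(x)^*$ define the row vector
$$\theta(g):=\left(\frac{D_1g}{g},\ldots,\frac{D_\nu g}{g}\right).$$
Then $\theta(gh)=\theta(g)+\theta(h)$. The **logarithmic Jacobian** of $g_1,\ldots,g_m$ is the matrix with rows $\theta(g_1),\ldots,\theta(g_m)$. Minors may have any size, and the empty minor is $1$.

We use the standard normal form for programs with few additions.

**Lemma 1.** *Suppose $f_1,\ldots,f_m$ are nonzero and $\sigma(f_1,\ldots,f_m)=s$. Then there are subgroups $G_0\subseteq\cdots\subseteq G_s$ of $K(x)^*$ such that:*

- *$G_0$ is generated by $K^*$ and the variables;*
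- *$G_j$ is generated by $G_{j-1}$ and a nonzero element $u_j=a_j+b_j$, where $a_j,b_j\in G_{j-1}$;*
- *$f_1,\ldots,f_m\in G_s$.*

**Proof.** Take an optimal program. A step $\pm$ in which an operand or the result is zero could be replaced by a free step, so there is no such step. Let $u_j$ be the result of the $j$th step $\pm$. Since $-1\in K^*$, we can write this step as a sum. By induction, each nonzero result obtained before the $(j+1)$st step $\pm$ lies in $G_j$. ∎

Fix such a chain, and set
$$q_j:=a_j/b_j\in G_{j-1},\qquad t_j:=a_j/u_j.$$
Differentiating $u_j=a_j+b_j$ gives $\theta(u_j)=t_j\theta(a_j)+(1-t_j)\theta(b_j)$. That is,
$$\theta(u_j)=\theta(b_j)+t_j\,\theta(q_j).\tag{1}$$
Let $A_j$ be the $K$-span of the products $\prod_{i\in S}t_i$ with $S\subseteq\{1,\ldots,j\}$.

**Lemma 2.** *For any $g_1,\ldots,g_m\in G_j$, every minor of their logarithmic Jacobian lies in $A_j$.*

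**Proof.** For $g\in G_0$, the vector $\theta(g)$ is an exponent vector and has entries in $K$. This settles $j=0$.

Let $j\ge1$, and consider a minor formed from the rows $\theta(g_1),\ldots,\theta(g_r)$. Write $g_l=h_lu_j^{\varepsilon_l}$, with $h_l\in G_{j-1}$ and $\varepsilon_l\in\mathbb Z$. By (1),
$$\theta(g_l)=\theta\big(h_lb_j^{\varepsilon_l}\big)+\varepsilon_lt_j\,\theta(q_j).$$
Expand the determinant by linearity in each row. Any term that uses $\theta(q_j)$ in two rows vanishes. The minor therefore equals
$$M_0+t_j\sum_{l=1}^r\varepsilon_lM_l,$$
where each of $M_0,\ldots,M_r$ is a minor of the logarithmic Jacobian of some elements of $G_{j-1}$. By induction these lie in $A_{j-1}$. ∎

**Corollary 1.** *If $f_1,\ldots,f_m$ are nonzero and $\sigma(f_1,\ldots,f_m)=s$, then the products of $k$ minors of their logarithmic Jacobian span a $K$-vector space of dimension at most $(k+1)^s$.*

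**Proof.** Each such product is a polynomial in $t_1,\ldots,t_s$ over $K$, of degree at most $k$ in each $t_j$. ∎

The exponents occurring in the program affect only the coefficients of these polynomials. This is why the bound does not depend on the number of multiplications.

### 3.2 Products of Vandermonde Determinants

From here on $x=(x_1,\ldots,x_n)$. For $I=\{i_1<\cdots<i_r\}\subseteq\{1,\ldots,n\}$ let
$$V_I:=\det\big(x_{i_a}^{\,c}\big)_{a,c=1}^r.$$
In the lexicographic order with $x_n>\cdots>x_1$, the leading monomial of $V_I$ is $x_{i_1}x_{i_2}^2\cdots x_{i_r}^r$, with coefficient $1$. So the exponent of $x_i$ in it is the rank of $i$ within $I$.

**Lemma 3.** *For all large $n$ there are integers $r=r(n)$ and $k=k(n)$, with*
$$r\le\frac{2n}{\log\log n}\qquad\text{and}\qquad k=(\log n)^{1+o(1)},$$
*such that the products $V_{I_1}\cdots V_{I_k}$ with $|I_1|=\cdots=|I_k|=r$ have at least $2^{(1-o(1))n\log n}$ distinct leading monomials.*

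**Proof.** Set
$$w:=\lceil\log\log n\rceil,\qquad\kappa:=\Big\lfloor\log\frac n{\log n}\Big\rfloor,\qquad C:=2^\kappa,\qquad m:=\Big\lfloor\frac{n-2C}{w}\Big\rfloor,$$
and take $r:=m+C$ and $k:=2\kappa(w-1)$. These have the stated sizes.

Divide the first $2C+mw$ indices, from left to right, into a **head** of length $C$, then $m$ **blocks** of length $w$, and then a **tail** of length $C$. A set of **offset** $c$, where $0\le c\le C$, consists of:

- the first $c$ indices of the head;
- exactly one index from each block;
- the first $C-c$ indices of the tail.

Such a set has $r$ elements, and its element in block $h$ has rank $c+h$.

Now take any array of bits $\beta(h,p,v)$, where $1\le h\le m$, $1\le p\le w-1$ and $0\le v<\kappa$. For each pair $(p,v)$ we form a set $I_{p,v}$ of offset $2^v$ and a set $I'_{p,v}$ of offset $0$, as follows. If $\beta(h,p,v)=1$, then $I_{p,v}$ takes the $p$th index of block $h$, and $I'_{p,v}$ takes the last index of that block. If $\beta(h,p,v)=0$, these two choices are exchanged. This gives $k$ sets in all.

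Consider the leading monomial of $\prod_{p,v}V_{I_{p,v}}V_{I'_{p,v}}$. For $p<w$, the $p$th index of block $h$ lies in exactly one of $I_{p,v}$ and $I'_{p,v}$ for each $v$, and in none of the other sets. Its variable therefore has exponent
$$\kappa h+\sum_{v=0}^{\kappa-1}\beta(h,p,v)\,2^v.$$
So the leading monomial determines $\beta$. There are $2^{\kappa(w-1)m}$ arrays, and $\kappa(w-1)m=(1-o(1))n\log n$. ∎

The minors we meet are not always equal to the $V_I$, but they are so to lowest order. The **lowest form** of a nonzero power series is its nonzero homogeneous part of least degree.

**Corollary 2.** *Let $L$ be a field, and let $r,k$ be as in Lemma 3. For each $r$-subset $I$, suppose that $M_I\in L(x)$ is regular at $x=0$, and that its lowest form is a nonzero constant multiple of $V_I$. Then, for any $\varphi\in L(x)^*$, the products of $k$ of the functions $\varphi M_I$ span an $L$-vector space of dimension at least $2^{(1-o(1))n\log n}$.*

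**Proof.** The common factor $\varphi^k$ does not affect the dimension. Choose one product of the $M_I$ for each leading monomial given by Lemma 3. The lowest forms of these products all have degree $kr(r+1)/2$, and they are linearly independent. Hence so are the products. ∎

### 3.3 The Three Tasks

We need one identity. The derivative $\partial e_c/\partial x_i$ is the elementary symmetric polynomial of degree $c-1$ in the remaining variables. Consequently
$$D_ie_c=\sum_{p=1}^c(-1)^{p-1}e_{c-p}\,x_i^p.$$
The matrix $(D_ie_c)$ thus arises from $(x_i^c)$ by triangular operations with diagonal entries $\pm1$. For $|I|=r$ this gives
$$\det\big(D_ie_c\big)_{i\in I,\ 1\le c\le r}=\pm V_I.\tag{2}$$

**Proof of Main Theorem 1.** Let $r,k$ be as in Lemma 3. For each task we find minors of the logarithmic Jacobian to which Corollary 2 applies.

*Task 1.* Take $L=K$. By (2), the minor with rows $e_1,\ldots,e_r$ and columns $I$ is
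$$\pm\frac{V_I}{e_1\cdots e_r}.$$

*Task 2.* Take $L=K(\alpha_0,\ldots,\alpha_{n-1})$. The entry in row $P(x_i)$ and column $\alpha_c$ is $\alpha_cx_i^c/P(x_i)$. The minor with rows $I$ and columns $\alpha_1,\ldots,\alpha_r$ is therefore
$$\frac{\alpha_1\cdots\alpha_r\,V_I}{\prod_{i\in I}P(x_i)}.$$
Its lowest form in $x$ is $\alpha_1\cdots\alpha_r\,\alpha_0^{-r}\,V_I$.

*Task 3.* Call the given values $v_1,\ldots,v_n$, and take $L=K(v_1,\ldots,v_n)$. The outputs are $\alpha=W^{-1}v$, where $W=(x_i^c)_{1\le i\le n,\ 0\le c<n}$. The entry in row $\alpha_c$ and column $v_i$ is $v_i(W^{-1})_{ci}/\alpha_c$. Use the rows $c\notin\{1,\ldots,r\}$ and the columns $i\notin I$. By Jacobi's formula for the minors of an inverse matrix, the resulting minor is
$$\pm\Big(\prod_{i\notin I}v_i\Big)V_I\cdot\frac1{\det W\cdot\prod_{c\notin\{1,\ldots,r\}}\alpha_c}.$$
The last factor does not depend on $I$.

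Functions that are independent over $L$ are independent over $K$. So in each case Corollaries 1 and 2 show that the additive complexity $s$ satisfies
$$(k+1)^s\ge2^{(1-o(1))n\log n}.$$
Since $\log(k+1)=(1+o(1))\log\log n$, we get $s\ge(1-o(1))\Lambda(n)$. ∎

**Remark 2.** The proof for Task 1 uses only $e_1,\ldots,e_r$, where $r\le2n/\log\log n$. In characteristic zero it also applies to the first $r$ power sums, since the determinant in (2) then becomes $r!\,V_I$. ∎

## 4. Logarithmic Hessians and Proving Main Theorem 2

The logarithmic Jacobian of a single function has only one row, so we differentiate again. For $g\ne0$ define the **logarithmic Hessian**
$$H(g):=\big(D_i\theta_l(g)\big)_{i,l},$$
where $i$ and $l$ range over all input variables. Note that $H(gh)=H(g)+H(h)$.

**Lemma 4.** *If $f\ne0$ and $\sigma(f)=s$, then the products of $k$ minors of $H(f)$ span a $K$-vector space of dimension at most $\big((k+1)(2k+1)\big)^s$.*

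**Proof.** We keep the notation of Section 3.1. Since $t_j=q_j/(1+q_j)$, we have $D_it_j=t_j(1-t_j)\theta_i(q_j)$. Differentiating (1) gives
$$H(u_j)=H(b_j)+t_jH(q_j)+t_j(1-t_j)\,\theta(q_j)^{\mathsf T}\theta(q_j).$$
Also, $H$ vanishes on $G_0$. By induction, for every $g\in G_j$ the matrix $H(g)$ is a combination of the matrices $\theta(q_i)^{\mathsf T}\theta(q_i)$ with $i\le j$, with rational functions as coefficients. In particular, there are rational functions $\omega_1,\ldots,\omega_s$ such that
$$H(f)=Q^{\mathsf T}\operatorname{diag}(\omega_1,\ldots,\omega_s)\,Q,$$
where $Q$ is the logarithmic Jacobian of $q_1,\ldots,q_s$.

By the Cauchy–Binet formula, the minor with rows $I$ and columns $J$ is
$$\det H(f)_{I,J}=\sum_{|S|=|I|}\Big(\prod_{j\in S}\omega_j\Big)\det Q_{S,I}\,\det Q_{S,J}.$$
By Lemma 2, the minors of $Q$ lie in $A_s$. Each minor of $H(f)$ is thus a polynomial over $K$ of degree at most $1$ in each $\omega_j$ and at most $2$ in each $t_j$. For a product of $k$ minors these degrees are at most $k$ and $2k$. ∎

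The next lemma covers all three polynomials of Main Theorem 2.

**Lemma 5.** *Let $x=(x_1,\ldots,x_n)$ and $y=(y_1,\ldots,y_p)$, with $p\ge r=r(n)$. Put $z_c:=e_c(1/y_1,\ldots,1/y_p)$ for $1\le c\le p$. Suppose that*
$$f=\mu_1(x)\,\mu_2(y)\,F(x,z),$$
*where $\mu_1,\mu_2$ are nonzero rational functions and $F$ is a polynomial with $F(0,z)=1$. Define*
$$T_{ic}:=D_{x_i}\!\left(\frac{\partial F/\partial z_c}{F}\right).$$
*Suppose that, for every $r$-subset $I$, the lowest form in $x$ of $\det(T_{ic})_{i\in I,\ 1\le c\le r}$ is a nonzero constant multiple of $V_I$. Then $\sigma(f)\ge(\frac12-o(1))\Lambda(n)$.*

**Proof.** Let $L:=K(y)$, and let $H'$ be the block of $H(f)$ with rows $x$ and columns $y$. The factors $\mu_1$ and $\mu_2$ contribute nothing to $H'$. So the chain rule gives
$$H'=TZ,\qquad Z:=(D_{y_l}z_c)_{c,l=1}^p.$$
By (2), applied to the variables $1/y_l$, the matrix $Z$ is invertible over $L$. Hence $T=H'Z^{-1}$. By Cauchy–Binet, every minor of $T$ is an $L$-linear combination of minors of $H(f)$.

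It follows from Lemma 4 that the products of $k$ minors of $T$ span an $L$-vector space of dimension at most $\big((k+1)(2k+1)\big)^{\sigma(f)}$. For $k=k(n)$, Corollary 2 shows that this dimension is at least $2^{(1-o(1))n\log n}$. Finally,
$$\log\big((k+1)(2k+1)\big)=(2+o(1))\log\log n.\qquad∎$$

**Proof of Main Theorem 2.**

*The symmetric polynomial.* Let $d:=\lfloor n/2\rfloor$. Rename the last $d$ variables $y_1,\ldots,y_d$, and let $x$ denote the other $n-d$. Since $e_{d-c}(y)=e_d(y)z_c$, we have
$$e_d(x,y)=e_d(y)\,F,\qquad F=1+\sum_{c=1}^de_c(x)\,z_c.$$
Thus $T_{ic}=D_{x_i}(e_c(x)/F)$, which equals $D_{x_i}e_c(x)$ plus terms of degree greater than $c$ in $x$. By (2), the minor in Lemma 5 has lowest form $\pm V_I$. For large $n$ we have $d\ge r(n-d)$, so Lemma 5 gives
$$\sigma(e_d)\ge\left(\tfrac12-o(1)\right)\Lambda(n-d)=\left(\tfrac14-o(1)\right)\Lambda(n).$$

*The resultant.* For any $p\ge r(n)$ we have
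$$R(x,y):=\prod_{i=1}^n\prod_{l=1}^p(y_l-x_i)=(y_1\cdots y_p)^n\,F,$$
where
$$F=\prod_{i=1}^nE(x_i),\qquad E(X):=1+\sum_{c=1}^p(-1)^cz_cX^c.$$
Here
$$\frac{\partial F/\partial z_c}{F}=(-1)^c\sum_i\frac{x_i^c}{E(x_i)},$$
so $T_{ic}$ equals $(-1)^cc\,x_i^c$ plus terms of higher degree. The minor in Lemma 5 has lowest form $\pm r!\,V_I$, which is nonzero in characteristic zero. Taking $p=n$ gives the stated bound.

*The Vandermonde determinant.* Rename the last $p:=\lceil2n/\log\log n\rceil$ variables $y_1,\ldots,y_p$, and let $x$ denote the other $n-p$. The determinant is $R(x,y)$ times a function of $x$ times a function of $y$. For large $n$ we have $p\ge r(n-p)$, so the preceding computation applies. Lemma 5 gives the bound
$$\left(\tfrac12-o(1)\right)\Lambda(n-p)=\left(\tfrac12-o(1)\right)\Lambda(n).\qquad∎$$

## 5. Proving Main Theorem 3

**Proof of Main Theorem 3.** Write $F:=F_{\gamma,\ell}$. Monomials are free, so $\sigma(F)\le N$.

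For the lower bound, expand the entries of $H(F)$ as power series in the variables $y$. The entry in row $x_{h,i}$ and column $y_{h',j}$ is
$$\frac{D_{x_{h,i}}D_{y_{h',j}}F}{F}-\frac{(D_{x_{h,i}}F)(D_{y_{h',j}}F)}{F^2}.$$
It has no term of degree $0$ in $y$. Its part of degree $1$ is $B^jy_{h,j}x_{h,i}^{B^j}$ if $h=h'$, and is $0$ otherwise.

For $S\subseteq\{1,\ldots,\gamma\}$, let $M(S,i,j)$ be the minor with rows $x_{h,i}$ and columns $y_{h,j}$, where $h$ ranges over $S$. Its lowest form in $y$ is
$$\prod_{h\in S}B^jy_{h,j}\,x_{h,i}^{B^j},$$
which is nonzero in characteristic zero.

Now take any array of $N$ digits $\delta(h,i,j)\in\{0,\ldots,B-1\}$, and form
$$\Pi_\delta:=\prod_{i=1}^{\ell}\prod_{j=0}^{\ell-1}\prod_{v=1}^{B-1}M\big(\{h:\delta(h,i,j)\ge v\},\,i,\,j\big).$$
This is a product of $k=\ell^2(B-1)$ minors. Its lowest form in $y$ is a nonzero constant times a monomial, in which $x_{h,i}$ has exponent
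$$\sum_{j=0}^{\ell-1}\delta(h,i,j)B^j.$$
Distinct arrays give distinct monomials, so the $B^N$ products $\Pi_\delta$ are linearly independent over $K$.

Since $B=\ell^3$, we have $(k+1)(2k+1)\le2\ell^{10}\le\ell^{11}$. Lemma 4 now gives $\ell^{3N}\le\ell^{11\sigma(F)}$. Hence $\sigma(F)\ge3N/11\ge N/4$. ∎

**Remark 3.** In this example $k\le\ell^5$ and $\sigma(F)\le N$, so the products of $k$ minors span a space of dimension at least $k^{3\sigma(F)/5}$. The estimate $k^{O(s)}$ of Lemma 4 therefore cannot be improved to $2^{O(s)}$.

On the other hand, a matrix with $O(n)$ rows and columns has only $2^{O(n)}$ minors. To reach dimension $2^{\Omega(n\log n)}$ we must multiply $\Omega(\log n)$ of them. The resulting factor $\log k$ is the source of the $\log\log n$ in Main Theorems 1 and 2. A bound of order $n\log n$, if it holds, will need a further idea. ∎

## References

[BS83] W. Baur and V. Strassen, The complexity of partial derivatives, *Theoret. Comput. Sci.* 22 (1983), 317–330.

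[BC76] A. Borodin and S. Cook, On the number of additions to compute specific polynomials, *SIAM J. Comput.* 5 (1976), 146–157.

[BCS97] P. Bürgisser, M. Clausen and M. A. Shokrollahi, *Algebraic Complexity Theory*, Springer, 1997.

[Gri82] D. Yu. Grigoriev, Lower bounds in algebraic computational complexity, *Zap. Nauchn. Sem. LOMI* 118 (1982), 25–82.

[Kho91] A. G. Khovanski, *Fewnomials*, Transl. Math. Monographs 88, American Mathematical Society, 1991.

[Mor73] J. Morgenstern, Note on a lower bound of the linear complexity of the fast Fourier transform, *J. ACM* 20 (1973), 305–306.

[NC26] *Exponential lower bounds for non-commutative circuits*, arXiv:2612.06725, 2026.

[Pan66] V. Ya. Pan, Methods of computing values of polynomials, *Russian Math. Surveys* 21 (1966), 105–136.

[Ris85] J.-J. Risler, Additive complexity and zeros of real polynomials, *SIAM J. Comput.* 14 (1985), 178–183.

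[Roj02] J. M. Rojas, Additive complexity and the roots of polynomials over number fields and $p$-adic fields, in *Algorithmic Number Theory (ANTS V)*, Lecture Notes in Comput. Sci. 2369, Springer, 2002.

[SS97] V. Shoup and R. Smolensky, Lower bounds for polynomial evaluation and interpolation problems, *Comput. Complexity* 6 (1996/97), 301–311.

[Str73] V. Strassen, Die Berechnungskomplexität von elementarsymmetrischen Funktionen und von Interpolationskoeffizienten, *Numer. Math.* 20 (1973), 238–251.
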